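# Brownian Motion of a Tracer Particle Coupled to a Bose Gas at Positive Temperature

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider the Hamiltonian equations for a classical tracer particle coupled to the sound waves of a Bose–Einstein condensate. At zero temperature a slow particle is known to move ballistically. We prove that at every positive temperature the motion is diffusive. The velocity distribution relaxes to the Maxwellian, the diffusion constant is finite and strictly positive, and the rescaled trajectory converges to Brownian motion. The mass, the coupling strength and the temperature are arbitrary and fixed, and the speed of the particle is not restricted. The result covers the interacting gas in every dimension and the ideal gas in dimension at least three, for interaction potentials of finite smoothness.

## 1. Background from Physics and Equations of Motion

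In the mean-field and Bogolubov limits, a heavy particle immersed in a condensed Bose gas obeys the equations

$$\dot X_t=\frac{P_t}{M},\qquad \dot P_t=\sqrt{\rho_0}\int\nabla_xW^{X_t}\,\operatorname{Re}\beta_t\,dx,\tag{1.1}$$

$$i\dot\beta_t=-\frac1{2m}\Delta\beta_t+\lambda\operatorname{Re}\beta_t+\sqrt{\rho_0}\,W^{X_t};\tag{1.2}$$

see [FGS1, FG1]. Here $X_t,P_t\in\mathbb R^d$ are the position and momentum of the particle, $\beta_t$ is the deviation of the condensate wave function from its ground state, and $W^X(x)=W(X-x)$. The case $\lambda>0$ (E-model) describes an interacting gas with speed of sound $\sqrt{\lambda/2m}$. The case $\lambda=0$ (B-model) describes an ideal gas. The Hamilton functional is

$$H=\frac{|P|^2}{2M}+\frac12\int\Big(\frac{|\nabla\beta|^2}{2m}+\lambda(\operatorname{Re}\beta)^2\Big)dx+\sqrt{\rho_0}\int W^X\operatorname{Re}\beta\,dx .$$

These equations have been studied at zero temperature, in three dimensions. A weakly coupled subsonic particle approaches a uniform motion [FG1]; see also [EFGSS]. Under suitable hypotheses, Cherenkov radiation slows a supersonic particle to the speed of sound [FG2], and stops a particle in the ideal gas [FGS2]. These results belong to a program of deriving friction and diffusion from reversible dynamics, reviewed in [F]. In this paper we ask whether the same equations produce Brownian motion when the gas is in thermal equilibrium.

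Brownian motion has been derived from classical mechanics for the periodic Lorentz gas [BS], and for a particle in a gas in heavy-mass or low-density limits [DGL, ST, BGS]; see [BL] for a recent mean-field limit. For a confined particle coupled to a classical field, return to equilibrium was proven in [JP]. For a heavy, weakly coupled quantum particle on a lattice, diffusion was proven in [DF, DK]. We know of no earlier result of this kind for (1.1)–(1.2). These equations present three difficulties. The field has no finite speed of propagation. The particle is repeatedly supersonic and can meet its own radiation. And a uniform subsonic motion feels no friction, so there is no linear damping to perturb around.

We now define the equilibrium state. By rescaling space, time and $\beta$, we set $2m$, $M$ and the temperature equal to $1$, and we absorb $\sqrt{\rho_0}$ into $W$. Let

$$\omega(k)=|k|\sqrt{\lambda+|k|^2},\qquad \zeta=(\lambda-\Delta)^{1/2}\operatorname{Re}\beta+(\lambda-\Delta)^{-1/2}W^X+i(-\Delta)^{1/2}\operatorname{Im}\beta .$$

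Let $\mathcal H=L^2(\mathbb R^d;\mathbb C)$, regarded as a real Hilbert space. Then $H=\frac12|P|^2+\frac12\|\zeta\|^2+\text{const}$. Thus, in the *Gibbs measure* $\mu$, the momentum is a standard Gaussian vector and $\zeta$ is an independent white noise over $\mathcal H$. We always take $X_0=0$.

Let $U(t,x)$ be the Fourier multiplier $e^{i(\omega(k)t-k\cdot x)}$. Put $e(t,x)=U(t,x)(\lambda-\Delta)^{-1/2}\nabla W$ and $\xi_t=U(t,0)\zeta_t$. For spherically symmetric $W$, Eqs. (1.1)–(1.2) become

$$\dot X_t=P_t,\qquad\dot P_t=\langle\xi_t,e(t,X_t)\rangle,\qquad\dot\xi_t=-P_t\cdot e(t,X_t).\tag{1.3}$$

The state seen from the particle is $Z_t=(P_t,U(t,X_t)^{-1}\xi_t)$. Eliminating $\xi_t$, we obtain

$$\dot P_t=F(t,X_t)-\int_0^tK(t-s,X_t-X_s)P_s\,ds .\tag{1.4}$$

Here $F(t,x)=\langle\xi_0,e(t,x)\rangle$ is a stationary Gaussian field, and the memory kernel is its covariance,

$$K(t,x)=\int\frac{|\hat W(k)|^2}{\lambda+|k|^2}\,k\otimes k\,\cos(\omega(k)t-k\cdot x)\,dk .\tag{1.5}$$

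All the randomness is in the initial condition.

The paper is organized as follows. Section 2 contains the main result, Theorem 2.1. Its part (1) is proven in Section 3, part (2) in Section 4, and parts (3) and (4) in Section 5. The technical estimates are proven in five appendices.

*Notations.* We write $\langle x\rangle=(1+|x|^2)^{1/2}$, and $a\lesssim b$ if $a\le Cb$ for a constant $C$ independent of the time horizon $T$. The norm of $H^{-\sigma}(\mathbb R)$ is $\|\cdot\|_{-\sigma}$. Probabilities $\mathbb P$ and expectations $\mathbb E$ refer to $\mu$ unless stated otherwise.

## 2. Statement of the Main Result

**Theorem 2.1.** *Let $\lambda>0$ and $d\ge1$, or $\lambda=0$ and $d\ge3$. Assume:*

**(A)** *$W$ is real and spherically symmetric, $\hat W$ is smooth, and for some $p$*

$$|\nabla^j\hat W(k)|\le C_j\langle k\rangle^{-p-j}\quad(j\ge0),\qquad|\hat W(k)|\ge c|k|^{-p}\quad\text{for large }|k|,$$

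*where $c>0$, and $\alpha:=(2p-d)/4$ is larger than $1$ and not an integer.*

**(B)** *The law $\nu$ of the initial state is absolutely continuous with respect to $\mu$.*

*Then the following statements hold, for every $\epsilon>0$.*

1. *Almost surely, $|X_t|=o(t^{1/2+\epsilon})$. In equilibrium, $\mathbb E|X_t|^q\le C_{q,\epsilon}t^{q/2+\epsilon}$ for all $q,t\ge1$.*
2. *The law of $P_t$ under $\nu$ converges in total variation to the Maxwellian, as $t\to\infty$.*
3. *There is a constant $D$, with $0<D<\infty$, such that in equilibrium*
$$\mathbb E\,X_t\otimes X_t=2Dt\,I+O(t^{9/10+\epsilon}).$$
4. *Under $\nu$, the process $(T^{-1/2}X_{Tt})_{t\ge0}$ converges in law in $C([0,\infty);\mathbb R^d)$, as $T\to\infty$, to $\sqrt{2D}$ times a standard Brownian motion.*

Hypothesis (A) is invariant under the rescaling of Section 1, so the theorem holds at all masses, densities and positive temperatures. In $d=3$ it is satisfied by $W=e^{-|x|}$, with $p=4$, and it is stable under adding a radial Schwartz function. It allows any finite degree of smoothness. It excludes the $C^\infty$ potentials of [FG1], about which we make no claim.

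Hypothesis (B) allows any initial momentum distribution with a density, for example one supported on subsonic velocities. By the Cameron–Martin theorem, the gas may start in its own equilibrium state, unperturbed by the particle.

The proof never linearizes the dynamics over long times. Its starting point is that the thermal force makes the trajectory rough. Fast waves can couple to this roughness and exert any prescribed force, including a slowly varying one. Hence the noise along the trajectory is non-degenerate, and we can compare the *law* of the trajectory with its laws under perturbed dynamics. A constant force gives part (1). A weak thermostat gives decay of correlations. A Galilei transformation gives $D>0$.

Several tools are borrowed. We use the work identity of [J], integration by parts on Gaussian space [N], and Bernstein's method of blocks. Noise that preserves the Gibbs measure was used to obtain ergodicity in [OVY]; here it is only an auxiliary device. Comparison of path measures is a familiar method for equations with memory, see [HMN].

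We fix the exponents

$$r=\lfloor\alpha\rfloor+2,\qquad\sigma=\alpha+\tfrac12,\qquad\alpha+1<b<\min(r,\alpha+\tfrac32).$$

The spectral density in (1.5) behaves like $|k|^{-4\alpha-d}$ at infinity. So $\partial_t^a\nabla^jK$ is bounded if $a+j/2<2\alpha$. Kolmogorov's criterion gives the following property of $F$.

**(H)** If $\gamma=\alpha-a-j/2>0$, then $\partial_t^a\nabla^jF$ is locally Hölder continuous, with any exponent below $\min(1,\gamma)$ in $t$ and below $\min(1,2\gamma)$ in $x$. The Hölder norms on $[-1,1]\times\{|x|\le R\}$ are at most $Y\langle R\rangle^{1/2}$, for a random variable $Y$ with finite moments of all orders.

**Lemma 2.2.** *Eq. (1.4) almost surely has a unique global solution, and the flow $Z_t$ preserves $\mu$. If a constant force $E$ is added to the right side of (1.4), then $\mathbb E\,e^{-E\cdot X_T}\le1$.*

*Proof.* Existence and uniqueness follow from (H), Picard iteration and Gronwall's inequality.

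Approximate (1.3) by alternating two steps of size $h$. In the first step we freeze $(t,X)$ and solve the linear equations for $(P,\xi)$. This acts on $Z$ by a fixed finite-dimensional rotation. In the second step we replace $(t,X)$ by $(t+h,X+hP)$. This fixes $P$ and acts on the field component of $Z$ by the unitary $U(h,hP)^{-1}$. Both steps preserve $\mu$, and the scheme converges almost surely by Gronwall's inequality.

In the presence of $E$, add the step $P\mapsto P+hE$ and attach to it the weight $\exp(-hE\cdot P-h^2|E|^2/2)$. The weighted step preserves $\mu$, so the product of all the weights has mean one. This product converges to $e^{-E\cdot X_T}$, and Fatou's lemma applies. ∎

## 3. An Application of the Work Identity: Proof of Part (1)

Fix a small $\epsilon>0$ and let $T$ be large. Set

$$\tau=T^{-\epsilon},\qquad\ell=\tau^{1-\eta},\qquad V=\tau^{-\kappa},\qquad\kappa=\eta/10,$$

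where $\eta>0$ is a small constant depending only on $\alpha$. The letter $\Lambda$ denotes a quantity $\tau^{-C}$, with $C$ independent of $\epsilon$ and $T$; it may change from line to line. An event holds *with overwhelming probability* if its complement has probability $O(T^{-A})$ for every $A$.

Let $\phi$ be a real even Schwartz function on $\mathbb R$ whose Fourier transform $\int\phi(y)e^{-i\nu y}dy$ equals $1$ for $|\nu|\le\frac14$ and vanishes for $|\nu|\ge\frac12$. Put $\psi(y)=2\phi(2y)-\phi(y)$. Its spectrum lies in $\frac14\le|\nu|\le1$.

We call a path $X$ on $[0,T]$ *regular* if it has an extension to $\mathbb R$ with the following two properties.

- **(R1)** $\|\dot X\|_{C^{\alpha+1-\kappa}(\mathbb R)}<V$.
- **(R2)** Every interval $I=[j\ell,(j+1)\ell]\subset[-1,T+1]$, $j\in\mathbb Z$, contains a point $t_I$ with
$$\Big|\int\psi(y)X_{t_I+\tau y}\,dy\Big|>\tau^{\alpha+2+\kappa}.$$

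Property (R2) says that the path is nowhere much smoother than (R1) guarantees. The regular paths form an open subset of $C^{\alpha+2-\kappa}[0,T]$.

**Lemma 3.1.** *The trajectory is regular with overwhelming probability.*

This lemma is proven in Appendix A.

A *test functional* $w$ is a finite linear combination, with coefficients in $\mathbb R^d$, of the distributions $\delta_t^{(j)}$ with $t\in[0,T]$ and $j\le r-2$. It belongs to $H^{-\sigma}$. For a fixed path $X$, let $K_X(t,s)=K(t-s,X_t-X_s)$. The key result of this section is a lower bound on this covariance.

**Proposition 3.2.** *Let $\Gamma=\tau^{-4\alpha-6}$. For every regular path $X$ and every test functional $w$,*

$$\|w\|_{-\sigma}^2\le\Gamma\,\langle w,K_Xw\rangle .$$

This proposition is proven in Appendix B.

We use it to compare (1.4) with equations of the form

$$\dot P_t=\tilde F(t,X_t)+E-\int_0^t\tilde K(t,s,X_t-X_s)(P_s+u)\,ds .\tag{3.1}$$

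Here $E,u\in\mathbb R^d$, the initial momentum is standard Gaussian, and $\tilde F$ is an independent centered Gaussian field with covariance $\tilde K$. In our three applications, $\tilde F$ and $\tilde K$ have the same regularity as $F$ and $K$.

Let $\tilde{\mathbb P}$ be the law of the solution on $[0,T]$. For a fixed path $X$, set $\Delta_X(t,s)=\tilde K(t,s,X_t-X_s)-K_X(t,s)$. Let $\mathfrak b_X(t)$ be the difference between the right sides of (3.1) and (1.4), with the Gaussian fields omitted.

**Proposition 3.3.** *Let $\mathcal G$ be an open set of regular paths. Suppose that $\|\mathfrak b_X\|_{H^\sigma[0,T]}\le\delta$ for all $X\in\mathcal G$.*

*(a) Let $A/T\le B\le A$. Suppose that, for all $X\in\mathcal G$ and all test functionals $w$, the function $f(s)=\langle w,\Delta_X(\cdot,s)\rangle$ satisfies*

$$\|f\|_{L^2[0,T]}\le A\|w\|_{-\sigma},\qquad\|f'\|_{H^{b-1}[0,T]}\le B\|w\|_{-\sigma}.$$

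*Then the laws of the trajectories satisfy*

$$\|\mathbb P-\tilde{\mathbb P}\|_{TV}\le\mathbb P(\mathcal G^c)+C\big(\Gamma\sqrt{TAB}+\sqrt\Gamma\,\delta\big).$$

*(b) If $\tilde K=K$, then for every open set $\mathcal O\subset C[0,T]$,*

$$\mathbb P(\mathcal O)\le\mathbb P(\mathcal G^c)+e^{\Gamma\delta^2/2}\,\tilde{\mathbb P}(\overline{\mathcal O})^{1/2}.$$

This proposition is proven in Appendix C.

We can now prove part (1). Let $\mathbf e$ be a unit vector. In (3.1), take $\tilde F=F$, $u=0$ and $E=(\Gamma T)^{-1/2}\mathbf e$. Then $\Gamma\delta^2\lesssim1$. By Lemma 2.2, $\tilde{\mathbb P}(\mathbf e\cdot X_T\le-R)\le e^{-|E|R}$. Proposition 3.3(b) and Lemma 3.1 therefore give

$$\mathbb P\big(\mathbf e\cdot X_T<-T^{\epsilon}\sqrt{\Gamma T}\big)=O(T^{-A})\quad\text{for every }A.$$

Thus $|X_T|\le\Lambda T^{1/2}$ with overwhelming probability. By stationarity of $P_t$, we also have $\mathbb E|X_T|^q\le C_qT^q$. Since $\epsilon$ is arbitrary, the moment bounds follow. The Borel–Cantelli lemma gives the almost sure bound for $\mu$, and hence for $\nu$. This proves part (1).

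We record a consequence. Call a regular path *good* if

$$\sup_{0\le s<t\le T}\frac{|X_t-X_s|}{|t-s|^{1/2}}<V.\tag{3.2}$$

By the moment bounds, stationarity and a union bound over integer times, the trajectory is good with overwhelming probability.

## 4. Loss of Memory: Proof of Part (2)

The main result of this section is the following decay of correlations.

**Proposition 4.1.** *Let $T\ge1$ and $0<n\le T$. Let $\Psi_-$ be a function of $P|_{[0,t_1]}$ and $\Psi_+$ a function of $P|_{[t_1+n,T]}$, with $|\Psi_\pm|\le1$. Then, for every $\epsilon>0$,*

$$|\mathbb E\Psi_-\Psi_+-\mathbb E\Psi_-\,\mathbb E\Psi_+|\le C_\epsilon T^{1/2+\epsilon}n^{-3/4}.$$

To prove it, we switch on a weak thermostat during the gap $[t_1,t_1+n]$. The thermostat will destroy the correlations, while hardly changing the law of the trajectory. We may assume $n\ge T^{2/3}$, since the bound is trivial otherwise. Put $\theta=n^{-1/2}$.

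We first describe one step of the thermostat, on the window $[0,\tau]$. Let $\chi_1,\chi_2\ge0$ be smooth functions of integral one, compactly supported in $(0,\frac12)$ and $(\frac12,1)$, respectively. Let $\vartheta_t=\theta\int_0^{t/\tau}\chi_1$. Take a new white noise $\xi'$ and new standard Gaussian vectors $\pi_1,\pi_2\in\mathbb R^d$, all independent. Solve (1.3) with $\xi$ and $e$ replaced by

$$(\xi,\xi',\pi_1,\pi_2),\qquad\big(\cos\vartheta_t\,e,\ \sin\vartheta_t\,e,\ \theta\tau^{-1}\chi_1(t/\tau)I,\ \theta\tau^{-1}\chi_2(t/\tau)I\big).\tag{4.1}$$

At time $\tau$, keep the particle and the field $\xi^{\rm new}=\cos\theta\,\xi_\tau+\sin\theta\,\xi'_\tau$, and discard the other variables. This defines a Markov operator $\mathcal K$ on functions of $Z$. The splitting argument of Lemma 2.2 applies unchanged and shows that $\mathcal K$ preserves $\mu$.

**Lemma 4.2.** *There is $c>0$ such that, for all bounded $f$, all $j\geq 0$ and all $A$,*

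$$\operatorname{Var}_\mu(\mathcal K^jf)\le\big(e^{-c\theta^2j}+C_AT^{-A}\big)\|f\|_\infty^2 .$$

This lemma is proven in Appendix D.

The *thermostatted dynamics* consists of $\lfloor n/\tau\rfloor$ consecutive steps starting at time $t_1$, and of the Hamiltonian flow at all other times. The particle is then coupled to a combination of independent copies of the field, whose coefficients form a unit vector $O(t)$. Hence the trajectory solves (3.1), with $E=u=0$ and

$$\tilde K(t,s,x)=\rho(t,s)K(t-s,x)+\theta^2\mathcal R(t,s),\qquad\rho(t,s)=O(t)\cdot O(s).$$

The kernel $\mathcal R$ comes from the vectors $\pi_i$. It vanishes for $|t-s|>\tau$, and its derivatives up to any fixed order are at most $\Lambda$.

Within one window, $\rho=\cos(\vartheta_t-\vartheta_s)$. If $s$ and $t$ lie in windows $i<j$, then $\rho=\cos(\theta-\vartheta_s)\cos^{j-i-1}\theta\,\cos\vartheta_t$. Therefore

$$|\rho-1|\le\min\big(2,\Lambda|t-s|/n\big),\qquad|\partial_t^i\partial_s^j\rho|\le\Lambda/n\quad(1\le i+j\le2r).\tag{4.2}$$

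**Lemma 4.3.** *(a) The laws on $[0,T]$ of the Hamiltonian and the thermostatted trajectories differ by at most $\Lambda T^{1/2}n^{-3/4}$ in total variation.*

*(b) If $T^{-1}\le|u|\le T^{-1/2}$, then the laws of $(X_t)_{t\le T}$ and $(X_t-ut)_{t\le T}$ differ by at most $\Lambda T^{1/2}|u|$ in total variation.*

This lemma is proven in Appendix E. Part (b) is used in Section 5.

*Proof of Proposition 4.1.* The thermostat preserves $\mu$, so it does not change $\mathbb E\Psi_-$ or $\mathbb E\Psi_+$. In the thermostatted dynamics, the conditional expectation of $\Psi_+$ given the history up to time $t_1$ equals $(\mathcal K^jf)(Z_{t_1})$, where $j=\lfloor n/\tau\rfloor$ and $|f|\le1$. Since $\theta^2j\ge T^\epsilon/2$, Lemma 4.2 shows that the covariance of $\Psi_-$ and $\Psi_+$ is $O(T^{-A})$ in that dynamics. Now apply Lemma 4.3(a), and recall that $\epsilon$ is arbitrary. ∎

To prove part (2), note that only the conditional expectation of $d\nu/d\mu$ given $(P_s)_{s\ge0}$ matters. By martingale convergence, it can be approximated in $L^1(\mu)$ by a bounded function $\Psi_-$ of $P|_{[0,t_1]}$, for some $t_1$. Proposition 4.1, with $T=t$ and $n=t-t_1$, gives

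$$\sup_{|f|\le1}\big|\mathbb E\Psi_-f(P_t)-\mathbb E\Psi_-\,\mathbb Ef(P_0)\big|\longrightarrow0 .$$

This proves part (2).

## 5. The Trajectory as $t\to\infty$: Proofs of Parts (3) and (4)

By symmetry under $O(d)$, the vector $X_t$ has mean zero and covariance $v(t)I$, for a scalar function $v$.

Let $S$ and $S'$ be the increments of one coordinate of $X$ over two adjacent intervals of total length $t\ge1$. We claim that, for $1\le i,j\le3$,

$$|\mathbb ES^iS'^j-\mathbb ES^i\,\mathbb ES'^j|\le C_\epsilon t^{(i+j)/2-1/10+\epsilon}.\tag{5.1}$$

Indeed, remove from the second interval an initial piece of length $n=t^{4/5}$, or all of it if it is shorter. By part (1), this changes $S'$ by $O(t^{2/5+\epsilon})$ in every $L^q$. By part (1) again, the remaining increments can be truncated at height $t^{1/2+\epsilon}$ with negligible error. Proposition 4.1 then yields (5.1), because $t^{1/2}n^{-3/4}=t^{-1/10}$.

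Taking $i=j=1$, we find

$$v(t+t')-v(t)-v(t')=O\big((t+t')^{9/10+\epsilon}\big).$$

Hence $v_\infty(t)=\lim_j2^{-j}v(2^jt)$ exists, is additive, and satisfies $v_\infty(t)=v(t)+O(t^{9/10+\epsilon})$ for $t\ge1$. Being non-negative and additive, it equals $2Dt$ for some $D\in[0,\infty)$.

Suppose that $D=0$. Take $|u|=T^{-1/2-1/100}$. Then $v(T)=o(|u|^2T^2)$, so $|X_T|<|u|T/2$ with probability tending to one. The laws of $X_T$ and $X_T-uT$ are then asymptotically singular. For small $\epsilon$, this contradicts Lemma 4.3(b). Hence $D>0$, and part (3) is proven.

We turn to part (4). Let $m_4(t)$ be the fourth moment of one coordinate of $X_t$. By (5.1) and part (3), $m_4(2t)\le2m_4(t)+Ct^2$ for $t\ge1$. Also $m_4(t)\le Ct^4$ for all $t$. Therefore $m_4(t)\le Ct^2$ for all $t$, and the rescaled trajectories are tight by Kolmogorov's criterion.

To identify the limit, fix $L$ and divide $[0,LT]$ into blocks of length $T^{19/20}$. Remove from each block an initial piece of length $T^{4/5}$. The removed pieces contribute $O(T^{1/20+2/5})=o(T^{1/2})$ in $L^2$. By repeated use of Proposition 4.1, the joint characteristic function of the remaining increments factorizes, up to an error $O(T^{1/20-1/10+\epsilon})$. Lyapunov's central limit theorem, part (3) and the bound on $m_4$ now give convergence of the finite-dimensional distributions. This proves part (4) for $\nu=\mu$.

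For general $\nu$, approximate the density by $\Psi_-$ as in Section 4. The motion before time $t_1+T^{4/5}$ is negligible on the diffusive scale. The later increments, up to time $LT$, are asymptotically independent of $\Psi_-$ by Proposition 4.1. This completes the proof of Theorem 2.1. ∎

## Appendix A. Proof of Lemma 3.1

By (1.4), (H) and Gronwall's inequality, $\sup_{|t|\le1}|P_t|$ has finite moments of all orders. We differentiate (1.4) successively, up to $r-2$ times. The memory term has $r-1$ continuous derivatives, since $r-1<2\alpha$. By (H), the norm $\|P\|_{C^{\alpha+1-\kappa}[-1,1]}$ therefore has finite moments of all orders.

Extend the trajectory from $[0,T]$ by smoothly cutting off $P$ outside $[-2,T+2]$. By stationarity and a union bound, (R1) holds with overwhelming probability. The cutoff changes the integrals in (R2) by $O(T^{-A})$. By stationarity again, it suffices to verify (R2) for $I=[0,\ell]$.

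Let $\alpha_0=\alpha-(r-2)\in(0,1)$ and $G(t)=\partial_t^{r-2}F(t,0)$. We claim that, for some $c>0$ and some $Y$ with finite moments of all orders,

$$\big|X^{(r)}_t-X^{(r)}_0-G(t)+G(0)\big|\le Y|t|^{\alpha_0+c}\qquad(|t|\le1).\tag{A.1}$$

In $X^{(r)}_t$, the memory term is Lipschitz. Every term with a spatial derivative of $F$ is Hölder continuous with any exponent below $\min(1,\alpha_0+\frac12)$, by (H). The remaining term is $(\partial_t^{r-2}F)(t,X_t)$. It differs from $G(t)$ by a power of $|X_t|$ with any exponent below $\min(1,2\alpha_0)$. This proves (A.1).

Write $\psi=(-1)^r\tilde\psi^{(r)}$, where $\tilde\psi$ is a Schwartz function with the same spectrum. By (A.1), with overwhelming probability, for $0\le j\le\ell/\tau$,

$$\tau^{-r}\int\psi(y)X_{j\tau+\tau y}\,dy=\gamma_j+O(V\ell^{\alpha_0+c}),\qquad\gamma_j=\int\tilde\psi(y)G(j\tau+\tau y)\,dy .$$

The $\gamma_j$ form a stationary Gaussian sequence. By (1.5) and hypothesis (A), their variance is comparable to $\tau^{2\alpha_0}$, and their covariances are $O(\tau^{2\alpha_0}\langle i-j\rangle^{-2})$. The covariance matrix thus has norm $O(\tau^{2\alpha_0})$. Gaussian concentration gives

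$$\sum_j|\gamma_j|^2\ge c'(\ell/\tau)\,\tau^{2\alpha_0}$$

with probability at least $1-Ce^{-c'\ell/\tau}$. On this event some $|\gamma_j|\gtrsim\tau^{\alpha_0}$. For small $\eta$ we have $V\ell^{\alpha_0+c}=o(\tau^{\alpha_0})$. Since $r+\alpha_0=\alpha+2$, property (R2) follows. ∎

## Appendix B. Proof of Proposition 3.2

Let $\Xi=\langle w,e(\cdot,X_\cdot)\rangle\in\mathcal H$, so that $\|\Xi\|^2=\langle w,K_Xw\rangle$. We estimate $w$ by pairing $\Xi$ with suitable wave packets.

Write $\phi_h=h^{-1}\phi(\cdot/h)$, and similarly for $\psi$. Decompose

$$w=w_0+\sum_hw_h,\qquad w_0=\phi_\ell*w,\qquad w_h=\psi_h*w,\qquad h=\ell,\ \ell/2,\ \ell/4,\dots$$

Put $\mathcal N^2=\sum_h(h/\ell)^{2\sigma}\|w_h\|_2^2$, which is finite. Then $\|w\|_{-\sigma}\lesssim\|w_0\|_2+\mathcal N$.

We write $f=O_r(\delta)$ if $|f^{(j)}(y)|\le C_A\delta\langle y\rangle^{-A}$ for all $j\le r$ and all $A$. Let $\mathcal S_0$ be the space of real vector-valued Schwartz functions with spectrum in $\frac14\le|\nu|\le1$.

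**Wave packets.** Fix a scale $h\le\ell$ and a center $t_0$. Introduce variables $y,z$ by $t=t_0+hy$ and $x=X_{t_0}+h^{1/2}z$. The path becomes a function $z(y)$ with $z(0)=0$ and $|z^{(j)}|\le Vh^{1/2}\ll1$ for $1\le j\le r$.

Let $q(\nu)=\operatorname{sgn}(\nu)\,h^{1/2}\omega^{-1}(|\nu|/h)$, where $\omega$ is regarded as a function of $|k|$. As $h\to0$, this function converges smoothly to $\operatorname{sgn}(\nu)|\nu|^{1/2}$ on $\frac14\le|\nu|\le1$. For a smooth amplitude $a(\nu,\mathbf n)$ supported in that range, with $a(-\nu,\mathbf n)=\overline{a(\nu,\mathbf n)}$, define

$$\Phi_a(y,z)=\int\!\!\int_{S^{d-1}}e^{i(\nu y-q(\nu)\mathbf n\cdot z)}\,\mathbf n\,a(\nu,\mathbf n)\,d\mathbf n\,d\nu .$$

All the amplitudes used below lie in a bounded subset of $C^\infty$. Integration by parts in $\nu$ shows that all derivatives of $\Phi_a$ decay rapidly in $y$ in the cone $|z|\le Vh^{1/2}|y|$. Taylor's formula then gives, for every $L$,

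$$\Phi_a(y,z(y))=\sum_{j<L}\frac{(z(y)\cdot\nabla)^j}{j!}\Phi_a(y,0)+O_r\big((Vh^{1/2})^L\big).\tag{B.1}$$

By the lower bound in (A), we can write $\Phi_a(y,z)=\langle\varphi,e(t,x)\rangle$ with

$$\varphi=U(t_0,X_{t_0})\varphi_0,\qquad\hat\varphi_0(k)=h^{d/4-\alpha}\tilde a(h^{1/2}k),$$

where $\tilde a$ is supported in a fixed annulus and bounded in $C^\infty$. For two centers $t_i,t_j$, integration by parts in $|k|$ gives

$$|\langle\varphi_i,\varphi_j\rangle|\lesssim h^{-2\alpha}\langle(t_i-t_j)/h\rangle^{-2}.$$

Consider now a family of centers $t_i$, with at most two in any interval of length $h$. For functions $f_i$, set

$$[f_i]=\big\langle w,h^{-1}f_i((\cdot-t_i)/h)\big\rangle,\qquad\|c_i\|_h^2=h\sum_i|c_i|^2 .$$

If $f_i(y)=\Phi_{a_i}(y,z_i(y))$, then $[f_i]=h^{-1}\langle\varphi_i,\Xi\rangle$. Schur's test yields

$$\|[f_i]\|_h\lesssim h^{-\sigma}\|\Xi_h\|,\tag{B.2}$$

where $\Xi_h$ is the Fourier restriction of $\Xi$ to the annulus $|k|\asymp h^{-1/2}$.

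Suppose instead only that $f_i=O_r(1)$. The contribution of $w_0$ to $\|[f_i]\|_h$ is $\lesssim\|w_0\|_2$, by the Cauchy–Schwarz inequality. The contribution of $w_{h'}$ is $\lesssim\min(1,(h'/h)^r)\|w_{h'}\|_2$; for $h'<h$, integrate by parts $r$ times first. Since $r>\sigma$,

$$\text{the contribution of }w-w_0\text{ to }\|[f_i]\|_h\text{ is }\lesssim(\ell/h)^\sigma\mathcal N.\tag{B.3}$$

**High frequencies.** For $f\in\mathcal S_0$, let $\mathcal Bf$ be the amplitude $c_d\,\mathbf n\cdot\hat f(\nu)$, with $c_d$ chosen so that $\Phi_{\mathcal Bf}(y,0)=f(y)$. By parity in $\mathbf n$, we have $\nabla\Phi_{\mathcal Bf}(y,0)=0$.

Take $f=\psi\mathbf e$, with $\mathbf e$ a unit vector. By (B.1), $\Phi_{\mathcal Bf}(y,z(y))=\psi(y)\mathbf e+O_r(Vh^{1/2})$. Moreover $[\psi\mathbf e]=\mathbf e\cdot w_h(t_i)$. Apply (B.2) and (B.3) on the grid $t_i=t_0+ih$, and average over $t_0$. This gives

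$$\|w_h\|_2\lesssim h^{-\sigma}\|\Xi_h\|+Vh^{1/2}\big(\|w_0\|_2+(\ell/h)^\sigma\mathcal N\big).$$

Multiply by $(h/\ell)^\sigma$, sum the squares, and absorb the term containing $\mathcal N$. We obtain

$$\mathcal N\lesssim\ell^{-\sigma}\|\Xi\|+V\ell^{1/2}\|w_0\|_2 .\tag{B.4}$$

**Low frequencies.** Here we use the roughness of the path. Take $h=\tau$ and a center $t_I$ from (R2). Let $z^*$ be the Taylor polynomial of $z$ at $0$, of degree $r$. Set $\varrho=\tau^{\alpha+3/2-2\kappa}$ and $\mathbf v=\int\psi z\,dy$. All moments of $\psi$ vanish, so (R1) and (R2) give

$$|(z-z^*)^{(j)}|\lesssim\varrho\langle y\rangle^{r+1}\quad(j\le r),\qquad\mathbf v=\int\psi\,(z-z^*)\,dy,\qquad|\mathbf v|\ge\tau^{3\kappa}\varrho .$$

Choose a symmetric orthogonal matrix $\mathsf M$ with $\mathsf M\mathbf v=|\mathbf v|\mathbf e$. The map $Q\mapsto\int\mathbf n\otimes\mathbf n\,Q(\mathbf n)\,d\mathbf n$ is a bijection from quadratic forms to symmetric matrices. So there is an amplitude $a_0=\hat\psi(\nu)Q(\mathbf n)/(iq(\nu))$ with $\nabla\Phi_{a_0}(y,0)=\psi(y)\mathsf M$.

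We correct $a_0$ so that the force along the polynomial path $z^*$ nearly vanishes. Fix $L\ge2$ with $(V\tau^{1/2})^{L-1}\le\varrho$. Let $\mathcal Qa$ denote the finite sum in (B.1), with $z$ replaced by $z^*$. Multiplication by a polynomial does not enlarge the spectrum, so $\mathcal Qa\in\mathcal S_0$. The operator $I-\mathcal Q\mathcal B$ is $O(V\tau^{1/2})$ on bounded subsets of $\mathcal S_0$. Define

$$a=a_0-\mathcal B\sum_{j<L}(I-\mathcal Q\mathcal B)^j\mathcal Qa_0 .$$

Then $\nabla\Phi_a(y,0)=\psi(y)\mathsf M$, and $\mathcal Qa=(I-\mathcal Q\mathcal B)^L\mathcal Qa_0=O_r(V\tau^{1/2}\varrho)$. Subtracting $\mathcal Qa$ from (B.1), we find

$$\Phi_a(y,z(y))=\psi(y)\,\mathsf M\,(z-z^*)(y)+O_r(V\tau^{1/2}\varrho).$$

Hence $f_I=\Phi_a(y,z(y))/|\mathbf v|$ is an approximate delta function:

$$f_I=O_r(\tau^{-3\kappa}),\qquad\int f_I\,dy=\mathbf e+O(\tau^{1/2-4\kappa}).$$

The contribution of $w_0$ to $[f_I]$ equals $w_0(t_I)\cdot\int f_I$, up to an error bounded by $C\tau^{-3\kappa}\int\langle(t-t_I)/\tau\rangle^{-2}|w_0'|\,dt$. We apply (B.2) and (B.3), sum over the coordinate vectors $\mathbf e$, and absorb the error in $\int f_I$. The result is

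$$\|w_0(t_I)\|_\tau\lesssim\tau^{-2\alpha-2-\kappa}\|\Xi\|+\tau^{1-3\kappa}\|w_0'\|_2+\tau^{-3\kappa}(\ell/\tau)^\sigma\mathcal N .$$

By the choice of $\phi$, we have $\ell\|w_0'\|_2\le\frac12\|w_0\|_2$. Therefore

$$\|w_0\|_{L^2(\bigcup I)}\le(\ell/\tau)^{1/2}\|w_0(t_I)\|_\tau+\tfrac12\|w_0\|_2 .$$

Since $w$ is supported in $[0,T]$ and $\phi$ decays rapidly, the $L^2$ norm of $w_0$ outside $\bigcup I$ is $\lesssim\ell\|w\|_{-\sigma}\lesssim\ell(\|w_0\|_2+\mathcal N)$. Recalling that $\ell/\tau=\tau^{-\eta}$, and using (B.4), we arrive at

$$\|w_0\|_2\lesssim\tau^{-2\alpha-5/2}\|\Xi\|+\big(\tau^{\eta/2-3\kappa}+\tau^{1/2-\eta(\sigma+1)-4\kappa}\big)\|w_0\|_2 .$$

For small $\eta$, both exponents in the parentheses are positive, so the last term can be absorbed. Together with (B.4), this gives $\|w\|_{-\sigma}\le\tau^{-2\alpha-3}\|\Xi\|$ for large $T$. ∎

## Appendix C. Proof of Proposition 3.3

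We approximate the trajectory by one that depends on finitely many successive observations of the force. Each observation is conditionally Gaussian.

**Discretization.** Write (1.4) as $\ddot X=\mathcal Y[X]$. Let $\mathcal Tf$ be the Taylor polynomial of $f$ at $0$, of degree $r-2$. Let $\mathsf b$ be the cardinal B-spline of degree $r$, supported in $[0,r+1]$. Define

$$\mathcal A_hf=\mathcal Tf+\sum_{i\ge1}(f-\mathcal Tf)(ih)\,\mathsf b(\cdot/h-i),$$

and let $X^h$ solve $\ddot X^h=\mathcal A_h\mathcal Y[X^h]$, with the original initial data.

Derivatives of the spline sum are spline sums of difference quotients. So $\mathcal A_h$ is uniformly bounded on $C^{\alpha'}$ for $r-2\le\alpha'<\alpha$, and converges to the identity in weaker Hölder norms. Also $\mathcal A_hf=\mathcal Tf$ on $[0,h]$, so the Taylor polynomial of $\mathcal Y[X^h]$ does not depend on $h$.

Gronwall's inequality now shows that $X^h\to X$ in $C^2[0,T]$. Successive differentiation and (H) bound $X^h$ in $C^{\alpha'+2}$. Hence $X^h\to X$ in $C^{\alpha+2-\kappa}[0,T]$, almost surely. The same holds for (3.1). Total variation is lower semicontinuous under weak convergence, and $\mathcal G$ and $\mathcal O$ are open. It therefore suffices to prove (a) and (b) for $X^h$, with constants independent of $h$.

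The path $X^h$ is a function of $P_0$ and of finitely many numbers $y_i=\langle w_i,\mathcal Y[X^h]\rangle$, $1\le i\le i_*$. These are the components of the derivatives at $0$, in increasing order, followed by the components of the values at $h,2h,\dots$. This function is the same for both equations. The part of the path needed to evaluate $y_i$ is determined by $P_0,y_1,\dots,y_{i-1}$. We call quantities determined by these data *predictable at step $i$*.

Define the matrix $\mathsf C_{ij}=\langle w_i,K_{X^h}w_j\rangle$, and let $\mathsf m_i$ be the contribution of the memory term to $y_i$. Define $\tilde{\mathsf C}$ and $\tilde{\mathsf m}$ likewise from (3.1), along the same path. Put $\Delta=\tilde{\mathsf C}-\mathsf C$. The leading blocks of size $i$, denoted by a subscript $[i]$, are predictable at step $i$.

**Matrix bounds.** Let $\mathsf S$ be the Gram matrix of the $w_i$ in $H^{-\sigma}$. In case (a), extend $f$ to $\mathbb R$ by higher-order reflection and a cutoff on scale $T$. Since $A/T\le B\le A$, we obtain

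$$|\langle w',f\rangle|\le\|w\|_{-\sigma}\|\mathfrak a(-i\partial_t)w'\|_2,\qquad\mathfrak a(\nu)=CB\,(B/A+|\nu|)^{-1}\langle\nu\rangle^{1-b}.$$

Let $\mathsf S'$ be the Gram matrix of the $w_i$ for the last norm. Let $\chi$ be a cutoff equal to $1$ near $[0,T]$, with $\|\chi\|_{H^\sigma}^2\lesssim T$. Because $b-\sigma>\frac12$,

$$\mathfrak h^2:=\operatorname{tr}(\mathsf S^{-1}\mathsf S')\le\|\mathfrak a(-i\partial_t)\,\chi\,\langle\partial_t\rangle^\sigma\|_{HS}^2\lesssim T\int\mathfrak a^2\langle\nu\rangle^{2\sigma}d\nu\lesssim TAB .$$

We may assume $\Gamma\mathfrak h\le\frac12$, since (a) is trivial otherwise. In case (b), take $\mathsf S'=0$.

If $X^h\in\mathcal G$, then Proposition 3.2 and the hypotheses give, for all vectors $v,v'$,

$$\mathsf C\ge\Gamma^{-1}\mathsf S,\qquad|v^T\Delta v'|^2\le(v^T\mathsf Sv)(v'^T\mathsf S'v'),\qquad|v^T(\tilde{\mathsf m}-\mathsf m)|^2\le\delta^2v^T\mathsf Sv .\tag{C.1}$$

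These inequalities imply $\tilde{\mathsf C}\ge(2\Gamma)^{-1}\mathsf S$. Let $N$ be the largest index for which the leading blocks satisfy (C.1). The event $\{N\ge i\}$ is predictable at step $i$, and $N=i_*$ when $X^h\in\mathcal G$.

On the leading blocks of size $N$, take Cholesky factorizations $\mathsf C=\mathsf L\mathsf L^T$ and $\tilde{\mathsf C}=\tilde{\mathsf L}\tilde{\mathsf L}^T$, with lower triangular factors. Put $z=\mathsf L^{-1}(y-\mathsf m)$. Each $y_i-\mathsf m_i$ is the white noise evaluated on a predictable vector. Gram–Schmidt orthogonalization and induction show that, on $\{N\ge i\}$, the variable $z_i$ is conditionally standard normal under $\mathbb P$. The same holds for $\tilde z=\tilde{\mathsf L}^{-1}(y-\tilde{\mathsf m})$ under $\tilde{\mathbb P}$.

Let $\hat{\mathbb P}$ use the conditional laws of $\tilde{\mathbb P}$ up to step $N$, and those of $\mathbb P$ afterwards. It agrees with $\tilde{\mathbb P}$ on $\{N=i_*\}$.

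**Proof of (a).** Define

$$\mathsf A=\tilde{\mathsf L}^{-1}\Delta\mathsf L^{-T}=\tilde{\mathsf L}^T\mathsf L^{-T}-\tilde{\mathsf L}^{-1}\mathsf L,\qquad g=\tilde{\mathsf L}^{-1}(\mathsf m-\tilde{\mathsf m}).$$

Then $|g|^2\le2\Gamma\delta^2$. The matrix $\tilde{\mathsf L}^T\mathsf L^{-T}$ is upper triangular. Hence, with $s_i=\mathsf L_{ii}/\tilde{\mathsf L}_{ii}$ and $u_i=\sum_{j<i}\mathsf A_{ij}z_j$,

$$\tilde z_i=s_iz_i-u_i+g_i,\qquad\mathsf A_{ii}=s_i^{-1}-s_i .$$

We use the formula for the relative entropy of two normal laws, together with $s^2-1-\log s^2\le(s-s^{-1})^2$. This gives

$$\operatorname{Ent}(\mathbb P\,|\,\hat{\mathbb P})\le\mathbb E\sum_{i\le N}\big(u_i^2+\mathsf A_{ii}^2+g_i^2\big).$$

The block $\mathsf A_{[i]}$ is predictable at step $i$. So the conditional expectation of $|\mathsf A_{[i]}z_{[i]}|^2$ equals

$$|\mathsf A_{[i-1]}z_{[i-1]}|^2+u_i^2+\sum_{j\le i}\mathsf A_{ji}^2 .$$

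Summing over $i$ and using (C.1), we get

$$\mathbb E\sum_{i\le N}(u_i^2+\mathsf A_{ii}^2)\le\mathbb E|\mathsf A_{[N]}z_{[N]}|^2\le2\Gamma\,\mathbb E\Big|\sum_{i\le N}z_i\mathsf W_i\Big|^2 .$$

Here $\mathsf W_i$ is the $i$-th row of $\mathsf L^{-1}(\mathsf S')^{1/2}$, which is predictable at step $i$. The last expectation therefore equals $\mathbb E\operatorname{tr}(\mathsf C_{[N]}^{-1}\mathsf S'_{[N]})$, which is at most $\Gamma\mathfrak h^2$. Thus

$$\operatorname{Ent}(\mathbb P\,|\,\hat{\mathbb P})\le2\Gamma^2\mathfrak h^2+2\Gamma\delta^2 .$$

Finally, $\|\mathbb P-\tilde{\mathbb P}\|_{TV}\le\mathbb P(N<i_*)+2\|\mathbb P-\hat{\mathbb P}\|_{TV}$. Pinsker's inequality proves (a).

**Proof of (b).** Now $\mathsf A=0$ and $|g|^2\le\Gamma\delta^2$. The density $\mathcal L=d\hat{\mathbb P}/d\mathbb P$ equals $\exp(-g\cdot z-\frac12|g|^2)$, with predictable $g_i$. Hence $\mathbb E\mathcal L^{-1}\le e^{\Gamma\delta^2}$. Apply the Cauchy–Schwarz inequality to $\mathcal L^{1/2}\mathcal L^{-1/2}$ on the event $\mathcal O\cap\{N=i_*\}$. ∎

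## Appendix D. Proof of Lemma 4.2

The idea is that any change of the initial state can be imitated by a change of the thermostat variables, at a cost $\theta^{-1}$.

Put $z=(P_0,\xi_0)$ and $z'=(\pi_1,\pi_2,\xi')$. Let $\nabla$ and $\nabla'$ denote derivatives in the corresponding Cameron–Martin directions, and let $\mathbb E'$ be the expectation over $z'$. Consider the map $G(z,z')=(X_\tau/\tau,\,P_\tau,\,\xi^{\rm new})$, where by (4.1)

$$\xi^{\rm new}=\cos\theta\,\xi_0+\sin\theta\,\xi'-\int_0^\tau\cos(\theta-\vartheta_t)\,P_t\cdot e(t,X_t)\,dt .$$

Let $F'(t,x)=\langle\xi',e(t,x)\rangle$. Let $R$ be the sum of $|P_0|$, $|\pi_1|$, $|\pi_2|$ and the suprema over $[0,1]\times\{|x|\le1\}$ of $F$, $F'$ and their first two spatial derivatives. Since $\alpha>1$, the variable $R$ has Gaussian tails and is Lipschitz in Cameron–Martin directions.

Suppose that $R\le2\tau^{-1/4}$. Then $|P_t|\lesssim\tau^{-1/4}$ and $|X_t|<1$ on $[0,\tau]$. Linearize the equation for $P$ in the direction $(h_1,h_2,h')$ of $z'$. We find

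$$\delta P_t=\theta\sum_ih_i\int_0^{t/\tau}\chi_i+O(\theta\tau\|h'\|)+O(\tau+\theta^2)\sup|\delta P| .$$

In a direction $h$ of $z$, we find in the same way that $\sup|\delta P|\lesssim\|h\|$. Hence, in operator norm,

$$\nabla G=O(1),\qquad\nabla'G=\theta\big(\mathsf J+O(\tau+\theta^2)\big),$$

where

$$\mathsf J(h_1,h_2,h')=\Big(\sum_ih_i\int(1-y)\chi_i\,dy,\ \ h_1+h_2,\ \ h'\Big).$$

The operator $\mathsf J$ is invertible, by the choice of the supports of $\chi_1$ and $\chi_2$. So, for a unit direction $h$ of $z$, the vector $u=(\nabla'G)^{-1}\nabla G\,h$ satisfies $\|u\|\lesssim\theta^{-1}$.

The second variations solve the same linearized equation. Their sources involve at most two spatial derivatives of $F$, $F'$, $K$ and $e$, and the factors $R$ are compensated by powers of $\tau$. A direction of $z'$ enters only through $\theta h_1$, $\theta h_2$ and the functions $\sin\vartheta_t\langle h',\nabla_x^je(t,X_t)\rangle$, $j\le1$. The map from $h'$ to these functions, in $L^2(dt/\tau)$, has Hilbert–Schmidt norm $O(\theta)$. Consequently

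$$\|\nabla'(\nabla G\,h)\|_{HS}+\|(\nabla')^2G(u,\cdot)\|_{HS}\lesssim\theta,\qquad\text{and so}\qquad\|\nabla'u\|_{HS}\lesssim1 .$$

Let $\Upsilon$ be a smooth function of $\tau^{1/4}R$, with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\operatorname{div}'$ be the Gaussian divergence in $z'$. It has mean zero and satisfies $\mathbb E'(\operatorname{div}'v)^2\le\mathbb E'\|v\|^2+\mathbb E'\|\nabla'v\|_{HS}^2$; see [N, Section 1.3]. Therefore $\mathbb E'(\operatorname{div}'\Upsilon u)^2\lesssim\theta^{-2}$.

Let $f$ be a smooth bounded cylinder function of $Z$, built from test functions with compact Fourier support. Its value at the end of the step is a smooth function of $G$, which we denote by $\bar f$. By construction, $\nabla_h\bar f=\nabla'_u\bar f$. Integration by parts gives

$$\nabla_h\,\mathbb E'[\Upsilon\bar f]=\mathbb E'\big[\bar f\,(\operatorname{div}'\Upsilon u+\nabla_h\Upsilon)\big].$$

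Taking the supremum over $h$, we obtain

$$\|\nabla\mathbb E'[\Upsilon\bar f]\|^2\lesssim\theta^{-2}\big(\mathcal Kf^2-(\mathcal Kf)^2\big)+\|f\|_\infty^2\,\mathbb P'(R\ge\tau^{-1/4}).$$

Now apply the Gaussian Poincaré inequality in $z$, use the invariance of $\mu$, and remove the cutoff. This yields

$$\operatorname{Var}(\mathcal Kf)\le C\theta^{-2}\big(\operatorname{Var}f-\operatorname{Var}\mathcal Kf\big)+C_AT^{-A}\|f\|_\infty^2 .$$

By approximation in $L^2(\mu)$, this inequality extends to all bounded measurable $f$. Rearranging, we get

$$\operatorname{Var}(\mathcal Kf)\le(1-c\theta^2)\operatorname{Var}f+C_A\theta^2T^{-A}\|f\|_\infty^2 .$$

The lemma follows by iteration. ∎

## Appendix E. Proof of Lemma 4.3

We apply Proposition 3.3(a), with $\mathcal G$ the set of good paths. In part (b), the path $X_t-ut$ solves (3.1), with $E=0$ and

$$\tilde F(t,x)=F(t,x+ut),\qquad\tilde K(t,s,x)=K\big(t-s,\,x+u(t-s)\big).$$

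Its initial momentum is shifted by $-u$, which costs at most $|u|$ in total variation. We set $\varepsilon=1/n$ in case (a), and $\varepsilon=|u|$ in case (b).

**Decay of the kernel.** Using a smooth radial partition of unity in (1.5), write $K=K_{\rm low}+\sum_NK_N$. The sum runs over $N=2,4,8,\dots$, and $K_N$ comes from $|k|^2\asymp N$. We have $K_{\rm low}=\nabla J$, where $J$ is obtained by replacing $k\otimes k\cos$ with $-k\sin$ in the integral.

We claim that, for $|x|\le2V|t|^{1/2}$ and bounded $a,j$,

$$|\partial_t^a\nabla^jK_N(t,x)|\le\Lambda N^{-2\alpha+a+j/2}\langle Nt\rangle^{-4},\tag{E.1}$$

$$|\partial_t^a\nabla^jJ(t,x)|\le\Lambda\langle t\rangle^{-1-a-j/2}.\tag{E.2}$$

Consider a dyadic shell $|k|\asymp q$. Note that $\omega'(q)\asymp\omega(q)/q$ and $\omega(q)\ge q^2$. If $\omega(q)|t|\ge CV^2$, it follows that $|x|\le\frac12\omega'|t|$ on the shell. Each integration by parts in $|k|$ then gains a factor $(\omega(q)|t|)^{-1}$. So the contribution of the shell is bounded by its absolute integral times $\Lambda\langle\omega(q)t\rangle^{-A}$, for any fixed $A$. This proves (E.1).

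For $q\lesssim1$, the absolute integral in (E.2) is

$$\lesssim\frac{q^{d+1+j}\,\omega(q)^a}{\lambda+q^2}\lesssim\omega(q)^{1+a+j/2}.$$

This is where we use that $\lambda>0$ or $d\ge3$. Summing over the shells gives (E.2). By (3.2), both bounds apply at all the points needed below.

**High frequencies.** Let $\Delta_N$ be the contribution of $K_N$ to $\Delta_X$. In both cases, for $i,j\le r$,

$$|\partial_t^i\partial_s^j\Delta_N(t,s)|\le\Lambda\varepsilon\,N^{-2\alpha-1+i+j}\langle N(t-s)\rangle^{-2}.\tag{E.3}$$

In case (a), this follows from (4.2), (E.1) and (R1). In case (b), we use that $K_N$ is even in $x$, so that $\nabla K_N(t,0)=0$. With $x_a=X_t-X_s+au(t-s)$, we have

$$\Delta_N=\int_0^1\!\!\int_0^1\nabla^2K_N(t-s,a'x_a)\big[u(t-s),x_a\big]\,da\,da' .$$

Since $|x_a|\le2V|t-s|$, the bound (E.3) follows from (E.1).

By Schur's test, $\Delta_N$ maps the dual of $H^i[0,T]$ to $H^j[0,T]$ with norm at most $\Lambda\varepsilon N^{-2\alpha-2+i+j}$. Interpolation gives the norm $\Lambda\varepsilon N^{b-\alpha-3/2}$ for $i=\sigma$ and $j=b$, and this is summable in $N$. So the high frequencies contribute $\Lambda\varepsilon$ to both $A$ and $B$.

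Again by (E.3), the $C^r$ norm of $\int_0^t\Delta_N(t,s)P_s\,ds$ is at most $\Lambda\varepsilon N^{r-2\alpha-2}$. This includes the boundary terms at $s=t$. In case (b), the additional term containing $u$ in (3.1) has $C^r$ norm at most $\Lambda|u|N^{r-2\alpha-1}$. Both bounds are summable, because $r<2\alpha+1$. So the high frequencies contribute $\Lambda\varepsilon\sqrt T$ to $\delta$.

**Low frequencies.** By (E.2) and (R1), the kernel $K_{\rm low}(t-s,X_t-X_s)$ is bounded by $\Lambda\langle t-s\rangle^{-3/2}$. Its derivatives, of order at least one and at most $r$ in each variable, are bounded by $\Lambda\langle t-s\rangle^{-2}$.

In case (b), (E.2) bounds $\Delta_{\rm low}$ and its derivatives by $\Lambda|u|\langle t-s\rangle^{-1}$. Absorbing $\log T$ into $\Lambda$, we may take $A=B=\Lambda|u|$ and $\delta=\Lambda|u|\sqrt T$. This proves (b).

In case (a), the term $\theta^2\mathcal R$ contributes $\Lambda/n$ to $A$ and $B$, and $\Lambda\sqrt T/n$ to $\delta$. For $(\rho-1)K_{\rm low}$ we use (4.2) and Schur's test, together with

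$$\int_0^T\min(1,t/n)\langle t\rangle^{-3/2}dt\lesssim n^{-1/2},\qquad\int_0^T(t/n)\langle t\rangle^{-2}dt\lesssim n^{-1}\log T .$$

The second bound applies as soon as a derivative falls on $K_{\rm low}$. A derivative falling on $\rho$ gives a factor $\Lambda/n$ times an integrable kernel. We may therefore take $A=\Lambda n^{-1/2}$ and $B=\Lambda/n$.

It remains to bound the drift. Evaluating the kernels at $(t-s,X_t-X_s)$, we have $K_{\rm low}P_s=-\frac d{ds}J-\partial_tJ$, where $\partial_t$ acts on the first argument. Since $\rho(t,t)=1$,

$$\int_0^t(\rho-1)K_{\rm low}P_s\,ds=(\rho(t,0)-1)J(t,X_t)+\int_0^t\big[(\partial_s\rho)J-(\rho-1)\partial_tJ\big]\,ds .$$

By (4.2) and (E.2), the right side and its first $r$ derivatives are at most $\Lambda/n$. Hence $\delta=\Lambda\sqrt T/n$. Since $\sqrt{AB}=\Lambda n^{-3/4}$, Proposition 3.3(a) proves (a). ∎

## References

[BGS] T. Bodineau, I. Gallagher, L. Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, *Invent. Math.* 203 (2016).

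[BL] T. Bodineau, P. Le Bris, Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas, arXiv:2602.16440.

[BS] L. A. Bunimovich, Ya. G. Sinai, Statistical properties of Lorentz gas with periodic configuration of scatterers, *Commun. Math. Phys.* 78 (1981).

[DF] W. De Roeck, J. Fröhlich, Diffusion of a massive quantum particle coupled to a quasi-free thermal medium, *Commun. Math. Phys.* 303 (2011).

[DGL] D. Dürr, S. Goldstein, J. L. Lebowitz, A mechanical model of Brownian motion, *Commun. Math. Phys.* 78 (1981).

[DK] W. De Roeck, A. Kupiainen, Diffusion for a quantum particle coupled to phonons in $d\ge3$, *Commun. Math. Phys.* 323 (2013).

[EFGSS] D. Egli, J. Fröhlich, Z. Gang, A. Shao, I. M. Sigal, Hamiltonian dynamics of a particle interacting with a wave field, *Comm. Partial Differential Equations* 38 (2013).

[F] J. Fröhlich, Irreversibility and the arrow of time, arXiv:2202.04619.

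[FG1] J. Fröhlich, Z. Gang, Ballistic motion of a tracer particle coupled to a Bose gas, arXiv:1302.0429.

[FG2] J. Fröhlich, Z. Gang, Emission of Cherenkov radiation as a mechanism for Hamiltonian friction, arXiv:1311.6377.

[FGS1] J. Fröhlich, Z. Gang, A. Soffer, Some Hamiltonian models of friction, arXiv:1011.1283.

[FGS2] J. Fröhlich, Z. Gang, A. Soffer, Friction in a model of Hamiltonian dynamics, arXiv:1110.6550.

[HMN] D. P. Herzog, J. C. Mattingly, H. D. Nguyen, Gibbsian dynamics and the generalized Langevin equation, arXiv:2111.04187.

[J] C. Jarzynski, Nonequilibrium equality for free energy differences, *Phys. Rev. Lett.* 78 (1997).

[JP] V. Jakšić, C.-A. Pillet, Ergodic properties of classical dissipative systems I, *Acta Math.* 181 (1998).

[N] D. Nualart, *The Malliavin Calculus and Related Topics*, 2nd ed., Springer, 2006.

[OVY] S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, *Commun. Math. Phys.* 155 (1993).

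[ST] D. Szász, B. Tóth, Towards a unified dynamical theory of the Brownian particle in an ideal gas, *Commun. Math. Phys.* 111 (1987).
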